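\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amsfonts,amssymb,clrscode}
\usepackage{mathptmx}

\newcommand{\abs}[1]{\vert #1 \vert}
\newcommand{\ket}[1]{\vert #1 \rangle}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\textsf{GL}}
\newcommand{\MEMB}{\textrm{MEMB}}
\newcommand{\CENT}{\textrm{CENT}}
\newcommand{\COMM}{\textrm{COMM}}
\newcommand{\tr}{\text{tr}}
\DeclareMathOperator{\Exp}{\mathbb{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{An Exponential Quantum Advantage\\ for Membership in Centralizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the one-way communication complexity of subgroup membership when the subgroup is a centralizer. In the simplest case Alice and Bob receive arbitrary elements $x$ and $y$ of a finite group $G$, and after one message from Alice, Bob must decide whether $xy=yx$. Writing $n$ for the input length $\lceil\log_2\abs{G}\rceil$, we prove the following.
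\begin{enumerate}
\item For an explicit family of groups of polynomial maps, membership in any centralizer can be decided with $O(\log n)$ qubits.
\item For the same groups, every bounded-error classical protocol needs $\Omega(\sqrt n)$ bits, even to decide whether two elements commute.
\item If Alice may hold any subgroup, the gap is at most essentially quadratic, unless $G$ has elements of extremely large prime-power order.
\end{enumerate}
Commutation in a finite group is thus a total function with an exponential gap between quantum and classical one-way communication. The largest such gap in the literature is quadratic.
\end{abstract}

\section{Introduction}

\paragraph{Background}
In a one-way protocol for a Boolean function $F(x,y)$, Alice holds $x$ and sends one message to Bob, who holds $y$ and announces the value. We write $R^1(F)$ and $Q^1(F)$ for the number of bits and of qubits needed to be correct with probability at least $2/3$ on every input. The players share no entanglement. Our quantum protocol uses no shared randomness either, whereas our classical lower bound allows it.

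A quantum message can be exponentially shorter than a classical one for relations \cite{BJK} and for partial functions \cite{GKKRW}. For total functions, nothing better than a factor of two \cite{Winter} was known for a long time. There has been much recent progress. Gavinsky \cite{Gav26a} obtained an exponential separation for a total function by a quantum protocol with two messages, and Le Gall \cite{LeGall} strengthened it. Anselm, Kundu, Lalonde and Nayak \cite{AKLN} showed that prior entanglement can shorten a single message exponentially. For one message without entanglement, Gavinsky \cite{Gav26b} found a total function with $Q^1=\Theta(\sqrt n)$ and $R^1=\Theta(n)$. That is the largest gap we are aware of in the literature.

\paragraph{The centralizer membership function}
Aaronson, Le Gall, Russell and Tani \cite{ALRT} suggested that a separation should be sought in group theory. In their function $\MEMB_G$, Alice holds a subgroup $H$ of a finite group $G$, Bob holds $y\in G$, and the value is $1$ exactly when $y\in H$. Alice can name $H$ with $O(\log^2\abs{G})$ bits, and a test of Watrous \cite{Watrous} uses $O(\log\abs{G})$ qubits. The separation they hoped for was therefore quadratic. The function of \cite{AKLN} is an instance of $\MEMB_G$ with small subgroups, but without entanglement it is as hard for quantum messages as for classical ones.

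We consider another natural class of subgroups. Let $\CENT_G$ be the restriction of $\MEMB_G$ to the centralizers
\[
C_G(S)=\{y\in G \mid xy=yx \text{ for all } x\in S\},\qquad S\subseteq G .
\]
This is a total function, since every centralizer may be paired with every element. The centralizers of single elements give the \emph{commutation function}, with domain $G\times G$:
\[
\COMM_G(x,y)=\begin{cases}1&\text{if } xy=yx,\\ 0&\text{otherwise.}\end{cases}
\]
Any protocol for $\CENT_G$ also computes $\COMM_G$.

\paragraph{Overview of our results}
We show that membership in centralizers has an exponential gap. The groups $G_N$ that we use consist of triangular polynomial maps of a seven-dimensional space over a prime field. Let $n=\lceil\log_2\abs{G_N}\rceil$.
\begin{itemize}
\item We give a quantum protocol for $\CENT_{G_N}$ with perfect completeness and $O(\log n)$ qubits. It works for any group having a small representation in which every nonidentity element is far from the identity matrix. The test itself is a standard one; compare \cite{Watrous,Montanaro} and \cite[\S5.1.5]{MdW}.

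\item We prove that $R^1(\COMM_{G_N})=\Omega(\sqrt n)$. This is the main result. Together with the protocol it gives $R^1=2^{\Omega(Q^1)}$ for a total function.

\item We explain why Alice's subgroups have to be restricted. For groups without elements of extremely large prime-power order, $R^1(\MEMB_G)\le Q^1(\MEMB_G)^{2+o(1)}$.
\end{itemize}
Two questions remain open. We do not determine where $R^1(\COMM_{G_N})$ lies between $\sqrt n$ and $n$. We also do not know whether the unrestricted function $\MEMB_G$ has a superquadratic gap for some of the groups that the last result leaves out.

The hard inputs have the shape of a hidden matching problem \cite{BJK,GKKRW}, with few matchings as in \cite{Gav16,AKLN}. Alice's element encodes polynomials $f$ and $h$. Bob's element encodes a reflection $\sigma$ of the plane, a random polynomial multiplier $g$, and a claimed value of
\[
h^-+g\cdot f^+ ,
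\]
where the signs denote odd and even parts with respect to $\sigma$. A false polynomial identity is false almost everywhere, which is why no promise is needed. Exact identities are usually easy to check by hashing, and the role of $g$ is to prevent this. We show that after a short message, $g\cdot f^+$ hides everything about $h^-$ except its residue modulo one polynomial of small degree. We then show that for most $\sigma$ the message says almost nothing about that residue.

The first step adapts the blockwise density of G\"o\"os et al.\ \cite{GLMWZ} and the density-restoring partition of G\"o\"os, Pitassi and Watson \cite{GPW}, with polynomial moduli in place of sets of coordinates. The second is an entropy argument in the manner of Shearer's inequality. Throughout, we must allow for the fact that Bob's group element also reveals $f^-$ exactly.

\section{Preliminaries}

Logarithms are in base $2$. The letter $p$ denotes an odd prime, and $\F=\F_p$.

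\paragraph{Probability}
We write $\Delta(A,B)$ for the total variation distance between the laws of $A$ and $B$. If $A$ takes values in a specified finite set $\Omega$, then $\Delta(A)$ is its distance from the uniform law on $\Omega$, and $D(A)=\log\abs{\Omega}-H(A)$ is its entropy deficiency. Pinsker's inequality gives $\Delta(A)^2\le D(A)$. If $\Omega$ is a coset of a subspace $W$ of an $\F$-vector space, the Cauchy--Schwarz inequality and Parseval's identity give
\begin{equation}\label{eq:fourier}
4\,\Delta(A)^2\le\sum_{\alpha}\bigl|\Exp\,\zeta^{\alpha(A)}\bigr|^2 ,\qquad \zeta=e^{2\pi i/p}.
\end{equation}
The sum contains one term for each nonzero linear functional on $W$, and $\alpha$ is any linear extension of that functional to the ambient space.

\paragraph{Binary forms}
A \emph{form} is a homogeneous polynomial in two variables over $\F$. The forms of degree $d$, together with $0$, make up a space $V_d$ of dimension $d+1$. For a nonzero form $A$, let $(A)_d$ be the space of its multiples in $V_d$. It has codimension $\min(\deg A,d+1)$. The intersection of $(A)_d$ and $(B)_d$ consists of the multiples of the least common multiple of $A$ and $B$. Counting dimensions, we obtain
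\begin{equation}\label{eq:gcd}
(A)_d+(B)_d=(\gcd(A,B))_d\qquad\text{whenever }\deg A+\deg B\le d+1 .
\end{equation}
Two tuples of forms are \emph{congruent modulo $A$} if $A$ divides every component of their difference. For tuples, $g\cdot f$ denotes $\sum_i g_if_i$.

The next fact belongs to Sylvester's theory of apolarity.

\begin{proposition}\label{prop:apolar}
For every linear functional $\alpha$ on $V_{2N-1}$ there is a nonzero form $\mu_\alpha$ of degree at most $N$ such that $\alpha$ vanishes on $(\mu_\alpha)_{2N-1}$, and every $\phi\in V_N$ with $\alpha(\phi V_{N-1})=0$ is a multiple of $\mu_\alpha$.
\end{proposition}
\begin{proof}
The condition $\alpha(\phi V_{N-1})=0$ consists of $N$ linear equations in the $N+1$ coefficients of $\phi$, so it has a nonzero solution. Let $\mu_\alpha$ be a nonzero form of least degree on whose multiples $\alpha$ vanishes. Then $\deg\mu_\alpha\le N$. If $\phi$ is any nonzero solution, \eqref{eq:gcd} shows that $\alpha$ vanishes on the multiples of $\gcd(\mu_\alpha,\phi)$. By minimality, $\mu_\alpha$ divides $\phi$.
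\end{proof}

\paragraph{Reflections}
A \emph{reflection} is a matrix $\sigma\in\GL_2(\F)$ with eigenvalues $1$ and $-1$, that is, with trace $0$ and determinant $-1$. It is determined by its ordered pair of eigenlines, so there are $p(p+1)$ reflections. Given $\sigma$, a form $A$ has even and odd parts
\[
A^{\pm}=\tfrac12\,(A\pm A\circ\sigma),
\]
and accordingly $V_d=V_d^+\oplus V_d^-$. For each $\sigma$ we fix nonzero linear forms $X,Y$ with $X\circ\sigma=X$ and $Y\circ\sigma=-Y$. Then
\begin{equation}\label{eq:parity}
V_{2d}^+=\{\phi(X^2,Y^2)\mid \phi\in V_d\},\qquad
V_{2d}^-=\{XY\,\eta(X^2,Y^2)\mid \eta\in V_{d-1}\}.
\end{equation}

\begin{proposition}\label{prop:coprime}
Let $A$ be a nonzero form of degree at most $d$, and let $\sigma$ be a uniformly random reflection. Then $A$ and $A\circ\sigma$ are coprime except with probability at most $2d^2/p$.
\end{proposition}
\begin{proof}
The form $A$ has at most $d$ roots on the projective line over the algebraic closure $\overline{\F}$. If the two forms have a common factor, then $\sigma$ maps some root $P$ to some root $P'$. Fix one of the at most $d^2$ pairs, and represent $P$ and $P'$ by nonzero vectors.

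The condition $\det(\sigma P,P')=0$ is linear in $\sigma$. It is not satisfied by all traceless matrices over $\F$, because these span the traceless matrices over $\overline{\F}$, which send $P$ to every vector. Its traceless solutions over $\F$ therefore lie in a two-dimensional space. On that space $\det\sigma+1$ is a nonzero polynomial of degree at most $2$, so it has at most $2p$ zeros. Each pair thus contributes probability at most $2/(p+1)$.
\end{proof}

\section{A quantum protocol for centralizers}\label{sec:quantum}

Let $\rho$ be a unitary representation of a finite group $G$, of dimension $d$ and with character $\chi$. We call $\rho$ \emph{separating} if $\Re\,\chi(c)\le d/2$ for every $c\neq1$ in $G$.

The complex $d\times d$ matrices form a Hilbert space with inner product $\tr(A^*B)$. For $x,y\in G$, define in this space the unit vector $\ket{\psi_x}=\rho(x)/\sqrt d$ and the unitary operator $U_y\colon A\mapsto\rho(y)A\rho(y)^{-1}$. The protocol is as follows.

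\begin{codebox}
\Procname{Protocol $\proc{Cent}(G,\rho)$}
\zi \const{Alice's input:} a centralizer $H=C_G(S)$.
\zi \const{Bob's input:} an element $y\in G$.
\zi \const{Bob's output:} a bit.
\li Alice chooses $x$ uniformly in the subgroup generated by $S$, and sends $\ket{\psi_x}$;
\li Bob applies a controlled $U_y$ to obtain $\frac1{\sqrt2}\bigl(\ket{0}\ket{\psi_x}+\ket{1}U_y\ket{\psi_x}\bigr)$;
\li Bob measures the control qubit in the basis $\ket{\pm}$, and outputs $1$ exactly when he sees $\ket{+}$.
\end{codebox}

\begin{proposition}\label{prop:quantum}
Suppose that $\rho$ is separating. Protocol $\proc{Cent}(G,\rho)$ always outputs $1$ if $y\in H$, and outputs $1$ with probability at most $7/8$ if $y\notin H$. Hence $Q^1(\CENT_G)=O(\log d)$.
\end{proposition}
\begin{proof}
For a given $x$, the output is $1$ with probability
\[
\frac12+\frac{\Re\,\chi(x^{-1}yxy^{-1})}{2d}.
\]
This equals $1$ if $x$ and $y$ commute, and is at most $3/4$ otherwise. If $y\in H$, they always commute. If $y\notin H$, the elements commuting with $y$ form a proper subgroup of $\langle S\rangle$, so Alice's choice lies outside it with probability at least $1/2$. Nine repetitions bring the error below $1/3$.
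\end{proof}

We now define the groups. Their orders are exponential in a power of the dimension of a separating representation.

\begin{definition}
For $N\ge3$, let $p$ be the least prime with $p\ge N^3$. The group $G_N$ consists of the maps of $\F^2\times\F^4\times\F$ given by
\[
(t,v,z)\longmapsto\bigl(Lt,\ \ \delta v+a(t),\ \ \delta z+g(t)\cdot v+b(t)\bigr),
\]
where $L\in\GL_2(\F)$, $\delta\in\{1,-1\}$, $a,g\in V_{2N}^4$ and $b\in V_{4N}$.
\end{definition}

These maps are bijections. They are closed under composition, because a linear substitution preserves each $V_d$ and a product of two forms in $V_{2N}$ lies in $V_{4N}$. So they form a group. Since $4N<p$, different parameters give different maps, and
\[
\abs{G_N}=2\,\abs{\GL_2(\F)}\,p^{20N+9}.
\]
By Bertrand's postulate $p\le2N^3$. The input length $n=\lceil\log\abs{G_N}\rceil$ therefore satisfies
\begin{equation}\label{eq:size}
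n=\Theta(N\log p)\qquad\text{and}\qquad \log p=\Theta(\log n).
\end{equation}

\begin{theorem}\label{th:upper}
The functions $\CENT_{G_N}$ and $\COMM_{G_N}$ can be computed with perfect completeness and soundness error at most $1/3$ by sending $O(\log n)$ qubits.
\end{theorem}
\begin{proof}
Let $\rho$ be the permutation representation on $\F^7$, of dimension $p^7$. Its character counts fixed points. The fixed points of a nonidentity element are zeros of a nonzero polynomial of degree at most $4N$. By the Schwartz--Zippel lemma they form at most a fraction $4N/p\le1/2$ of all points. So $\rho$ is separating, and we apply Proposition~\ref{prop:quantum} and \eqref{eq:size}.
\end{proof}

\section{The classical lower bound}\label{sec:classical}

In this section $N$ is large, $p$ is as in the definition of $G_N$, and $r$ is an integer with $1\le r\le N/4$ that will be chosen later. We first prove three statements about random forms, and then apply them to commutation.

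\paragraph{Restoring density}
A random tuple of forms with nearly full min-entropy may still be predictable modulo some forms. The following partition confines this predictability to one modulus of small degree.

\begin{definition}
Let $\mu$ be a nonzero form of degree at most $r$. A random variable $\phi\in V_N^4$ is \emph{dense outside $\mu$} if it is constant modulo $\mu$ and, for every nonzero form $\mu'$ with $1\le\deg\mu'\le N$, every congruence class modulo $\mu\mu'$ has probability at most $p^{-3\deg\mu'}$.
\end{definition}

\begin{proposition}\label{prop:partition}
Let $0<\epsilon<1$, and suppose that the random variable $\phi\in V_N^4$ takes each value with probability at most $\epsilon p^r/\abs{V_N^4}$. Then there is a partition of $V_N^4$ into sets $B_0,B_1,\dots,B_\ell$ such that $\Pr[\phi\in B_0]\le\epsilon$ and, for each $j\ge1$, the variable $\phi$ conditioned on $B_j$ is dense outside some form $\mu_j$ of degree at most $r$.
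\end{proposition}
\begin{proof}
We remove the sets $B_1,B_2,\dots$ one at a time. Let $B$ be the set that remains. If it has probability at most $\epsilon$, we put $B_0=B$ and stop. Otherwise we condition on $B$, after which each value has probability at most $p^r/\abs{V_N^4}$.

Call a nonzero form $\mu$ \emph{heavy} if $\deg\mu\le N+r$ and some class modulo $\mu$ has conditional probability at least $p^{-3\deg\mu}$. The constant form $1$ is heavy. Choose a heavy form $\mu$ of the largest possible degree $s$, and let the next set $B_j$ be the intersection of $B$ with a class that witnesses this.

A class modulo $\mu$ contains a fraction $p^{-4\min(s,N+1)}$ of $V_N^4$. Hence
\[
4\min(s,N+1)-3s\le r .
\]
If $s>N+1$, the left side is at least $N+4-3r$, which exceeds $r$. So $s\le N+1$, and the inequality says that $s\le r$.

Now let $1\le\deg\mu'\le N$. Then $s<\deg(\mu\mu')\le N+r$, so $\mu\mu'$ is not heavy. Given $B_j$, each class modulo $\mu\mu'$ therefore has probability at most $p^{-3(s+\deg\mu')}/p^{-3s}=p^{-3\deg\mu'}$.
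\end{proof}

\paragraph{Masking}
A random multiple of a dense tuple hides any other form, apart from its residue modulo $\mu$. This holds even when that form is correlated with the tuple. Below, $\eta\bmod\mu$ is regarded as an element of $V_{2N-1}/(\mu)_{2N-1}$, and $\Delta(\eta\bmod\mu\mid\phi)$ is the distance from uniform of its law given the value of $\phi$.

\begin{proposition}\label{prop:mask}
Let $\phi\in V_N^4$ and $\eta\in V_{2N-1}$ be jointly distributed, with $\phi$ dense outside $\mu$. Let $\gamma\in V_{N-1}^4$ and $u\in V_{2N-1}$ be uniform, independent of each other and of $(\phi,\eta)$. Then
\[
\Delta\bigl((\gamma,\ \eta+\gamma\cdot\phi),\ (\gamma,u)\bigr)\ \le\ \Exp_\phi\,\Delta(\eta\bmod\mu\mid\phi)+p^{-1/2}.
\]
\end{proposition}
\begin{proof}
For each value of $\phi$, couple $\eta\bmod\mu$ optimally with a uniform residue. Whenever the two differ, replace $\eta$ by a representative of the uniform residue. This changes $\eta$ with probability $\Exp_\phi\,\Delta(\eta\bmod\mu\mid\phi)$. So it suffices to prove the bound $p^{-1/2}$ when $\eta\bmod\mu$ is uniform and independent of $\phi$.

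Put $W=(\mu)_{2N-1}$. Since $\phi$ is constant modulo $\mu$, the coset of $W$ containing $\eta+\gamma\cdot\phi$ is determined by $\gamma$ and $\eta\bmod\mu$, and for each $\gamma$ this coset is uniformly distributed. We now condition on a value of $\eta\bmod\mu$, which does not change the law of $\phi$. Let $\Delta_\gamma$ be the distance of $\eta+\gamma\cdot\phi$ from the uniform law on its coset. It remains to show that $\Exp_\gamma\Delta_\gamma\le p^{-1/2}$.

Let $\alpha$ be a linear functional on $V_{2N-1}$ that does not vanish on $W$, and let $\mu_\alpha$ be given by Proposition~\ref{prop:apolar}. Write the least common multiple of $\mu$ and $\mu_\alpha$ as $\mu\mu'$, and let $s=\deg\mu'$. Then $s\le N$. Also $s\ge1$, since otherwise $\mu_\alpha$ would divide $\mu$ and $\alpha$ would vanish on $W$. If $(\tilde\phi,\tilde\eta)$ is an independent copy of $(\phi,\eta)$, then
\[
\Exp_\gamma\Bigl|\Exp_{\phi,\eta}\,\zeta^{\alpha(\eta+\gamma\cdot\phi)}\Bigr|^2
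=\Exp\Bigl[\zeta^{\alpha(\eta-\tilde\eta)}\ \Exp_\gamma\,\zeta^{\alpha(\gamma\cdot(\phi-\tilde\phi))}\Bigr].
\]
The inner average is zero unless $\alpha((\phi_i-\tilde\phi_i)V_{N-1})=0$ for all four indices $i$. In that case $\phi$ and $\tilde\phi$ are congruent modulo $\mu_\alpha$, by Proposition~\ref{prop:apolar}. They are always congruent modulo $\mu$, so they are then congruent modulo $\mu\mu'$. By density, the displayed quantity is at most $p^{-3s}$.

We count the terms of \eqref{eq:fourier} that have a given value of $s$. Up to scalars there are $(p^{s+1}-1)/(p-1)\le2p^s$ choices of $\mu'$. The functional $\alpha$ vanishes on $(\mu\mu')_{2N-1}$, which has codimension $s$ in $W$. So for each $\mu'$ there are at most $p^s$ possible restrictions of $\alpha$ to $W$. Therefore
\[
4\,\Exp_\gamma\Delta_\gamma^2\le\sum_{s\ge1}2p^{2s}\,p^{-3s}=\frac{2}{p-1}\le\frac4p ,
\]
and the Cauchy--Schwarz inequality completes the proof.
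\end{proof}

\paragraph{Residues of odd parts}
We next show that the residue left unmasked is nearly uniform for most reflections. It is important that the modulus may depend on the reflection. For $h\in V_{4N}$ and a reflection $\sigma$, let $\eta_\sigma(h)\in V_{2N-1}$ be the form that corresponds to $h^-$ under \eqref{eq:parity}.

\begin{proposition}\label{prop:residue}
Let $h$ be a random variable in $V_{4N}$. For each reflection $\sigma$, fix a nonzero form $\mu_\sigma$ of degree at most $r$. Then, for a uniformly random reflection,
\[
\Exp_\sigma\,\Delta\bigl(\eta_\sigma(h)\bmod\mu_\sigma\bigr)^2\ \le\ \frac{2r}{N}\,D(h)+\frac{8N^2}{p}.
\]
\end{proposition}
\begin{proof}
The map $\pi_\sigma\colon h\mapsto\eta_\sigma(h)\bmod\mu_\sigma$ is linear and surjective. Let $\Lambda_\sigma$ be the space of linear functionals on $V_{4N}$ that factor through it. Put $m_\sigma=\mu_\sigma(X^2,Y^2)$, in the coordinates attached to $\sigma$. This is an even form of degree at most $2r$. Each $\lambda\in\Lambda_\sigma$ has two properties.
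\begin{enumerate}
\item[(a)] $\lambda(A\circ\sigma)=-\lambda(A)$ for all $A\in V_{4N}$, because $\lambda(A)$ depends only on $A^-$.
\item[(b)] $\lambda$ vanishes on $(m_\sigma)_{4N}$. Indeed $(m_\sigma B)^-=m_\sigma B^-$, so $\eta_\sigma(m_\sigma B)$ is a multiple of $\mu_\sigma$.
\end{enumerate}

Let $k=\lfloor N/r\rfloor\ge N/(2r)$, and choose independent uniform reflections $\sigma_1,\dots,\sigma_k$. The form $A_j=\prod_{i<j}m_{\sigma_i}$ has degree at most $2N$ and is independent of $\sigma_j$. Call $j$ \emph{good} if $A_j$ and $A_j\circ\sigma_j$ are coprime. By Proposition~\ref{prop:coprime}, each $j$ is good except with probability at most $8N^2/p$.

We claim that for good $j$,
\[
\Lambda_{\sigma_j}\cap\sum_{i<j}\Lambda_{\sigma_i}=\{0\}.
\]
A functional in this intersection vanishes on $(A_j)_{4N}$, by (b) for the indices $i<j$. By (a) for the index $j$, it also vanishes on $(A_j\circ\sigma_j)_{4N}$. By \eqref{eq:gcd} these two spaces span $V_{4N}$, which proves the claim.

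The spaces $\Lambda_{\sigma_j}$ with $j$ good are thus linearly independent. Equivalently, the linear map $(\pi_{\sigma_j})_{j\text{ good}}$ is onto the product of the ranges. A surjective linear map does not increase entropy deficiency, and entropy is subadditive. Hence, for every choice of the reflections,
\[
\sum_{j\text{ good}}\Delta(\pi_{\sigma_j}h)^2\le\sum_{j\text{ good}}D(\pi_{\sigma_j}h)\le D(h).
\]
Each of the other indices has $\Delta(\pi_{\sigma_j}h)^2\le1$. We take expectations and divide by $k$.
\end{proof}

\paragraph{Commutation}
We can now prove the main result.

\begin{theorem}\label{th:lower}
For all sufficiently large $N$, every classical one-way protocol for $\COMM_{G_N}$ with error at most $1/3$ uses more than $\frac1{20}\sqrt{N\log p}$ bits, even with shared randomness.
\end{theorem}
\begin{proof}
Suppose that there is a protocol whose messages are strings of $C=\lfloor\frac1{20}\sqrt{N\log p}\rfloor$ bits. Put
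\[
\epsilon=\frac1{32},\qquad r=\Bigl\lceil\frac{C+10}{\log p}\Bigr\rceil .
\]
For large $N$ we have $r\le\frac1{10}\sqrt{N/\log p}\le N/4$, and so
\begin{equation}\label{eq:parameters}
2^C/\epsilon\le\epsilon p^r,\qquad 2rC/N\le1/100 .
\end{equation}

\medskip
\noindent{\bf The inputs}
For $f\in V_{2N}^4$ and $h\in V_{4N}$, give Alice the element
\[
x\colon(t,v,z)\longmapsto\bigl(t,\ \ 2f(t)-v,\ \ 2h(t)-z\bigr).
\]
On the fiber over $t$ it is the inversion through the point $(f(t),h(t))$. For a reflection $\sigma$, a tuple $g\in(V_{2N}^-)^4$ and a form $w\in V_{4N}^-$, give Bob the element
\[
y\colon(t,v,z)\longmapsto\bigl(\sigma t,\ \ v-2f^-(t),\ \ z+2g(t)\cdot(v-f^-(t))-2w(t)\bigr).
\]
Both maps belong to $G_N$, and $y$ is determined by $(\sigma,g,f^-,w)$.

The map $y$ sends the fiber over $t$ affinely onto the fiber over $\sigma t$. An affine bijection conjugates the inversion through a point to the inversion through its image. So $x$ and $y$ commute exactly when
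\[
y\bigl(t,f(t),h(t)\bigr)=\bigl(\sigma t,f(\sigma t),h(\sigma t)\bigr)\qquad\text{for all }t\in\F^2 .
\]
The middle coordinates always agree, because $f\circ\sigma=f-2f^-$. The last coordinates agree when $h+2g\cdot f^+-2w=h-2h^-$. Forms of degree less than $p$ are determined by their values, so
\begin{equation}\label{eq:commute}
xy=yx\quad\Longleftrightarrow\quad w=h^-+g\cdot f^+ .
\end{equation}

Choose $f$, $h$ and $\sigma$ independently and uniformly. Then choose $g\in(V_{2N}^-)^4$ and $w_0\in V_{4N}^-$ independently and uniformly, and put $w_1=h^-+g\cdot f^+$. With $w=w_1$ the elements always commute. With $w=w_0$ they commute with probability $p^{-2N}$. The acceptance probabilities in the two experiments therefore differ by at least $1/3-p^{-2N}$. Fix all the randomness of the protocol so that this remains true. The message is now a function $M=M(f,h)$, and
\begin{equation}\label{eq:advantage}
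\Delta^*:=\Delta\bigl((M,\sigma,f^-,g,w_1),\ (M,\sigma,f^-,g,w_0)\bigr)\ \ge\ \frac13-p^{-2N}.
\end{equation}
We will show that $\Delta^*$ is smaller than this.

\medskip
\noindent{\bf Reduction to a residue}
Fix $\sigma$. Let $\phi\in V_N^4$, $\gamma\in V_{N-1}^4$ and $\eta=\eta_\sigma(h)$ correspond under \eqref{eq:parity} to $f^+$, $g$ and $h^-$. Then $w_1$ corresponds to $\eta+\gamma\cdot\phi$. The tuple $\phi$ is uniform and independent of $f^-$, and $\gamma$ is uniform and independent of $(f,h)$.

Call a value of $(M,f^-)$ \emph{rare} if the probability of that message, given that value of $f^-$, is less than $\epsilon2^{-C}$. The rare values have total probability at most $\epsilon$. Given any other value, $\phi$ takes each of its values with probability at most $(2^C/\epsilon)/\abs{V_N^4}$. By \eqref{eq:parameters} we may apply Proposition~\ref{prop:partition} to this conditional law.

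Let $J$ be the index of the part containing $\phi$, and let $\mu=\mu_J$ if $J\ge1$. For rare values put $J=0$, and whenever $J=0$ put $\mu=1$. We do this for every $\sigma$. Then $\Pr[J=0]\le2\epsilon$, and $\deg\mu\le r$ always. Moreover, $J$ and $\mu$ are functions of $(\sigma,M,f)$: they depend on $h$ only through the message.

Appending $J$ to both tuples in \eqref{eq:advantage} cannot decrease their distance. Condition on a value of $(\sigma,M,f^-,J)$ with $J\ge1$. Then $\phi$ is dense outside $\mu$, and $\gamma$ is still uniform and independent of $(\phi,\eta)$, so Proposition~\ref{prop:mask} applies. Conditioning further on $\phi$ is the same as conditioning on $(\sigma,M,f)$. Averaging, we obtain
\begin{equation}\label{eq:reduction}
\Delta^*\le2\epsilon+p^{-1/2}+\Exp_{\sigma,M,f}\,\Delta\bigl(\eta_\sigma(h)\bmod\mu\ \big|\ \sigma,M,f\bigr).
\end{equation}

\medskip
\noindent{\bf The residue is nearly uniform}
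Now fix $(M,f)$ and let $\sigma$ vary. Since $\sigma$ is independent of $(f,h)$, it is still uniform, and the conditional law of $h$ does not depend on it. The modulus $\mu$ is now a function of $\sigma$ alone. So Proposition~\ref{prop:residue} applies to the conditional law of $h$.

The entropy deficiency of this law, averaged over $(M,f)$, is
\[
H(h)-H(h\mid M,f)=I(h:M\mid f)\le C ,
\]
because $h$ is uniform and independent of $f$. By the Cauchy--Schwarz inequality, \eqref{eq:parameters} and $p\ge N^3$, the last term of \eqref{eq:reduction} is at most
\[
\sqrt{\frac{2rC}{N}+\frac{8N^2}{p}}\ \le\ \sqrt{\frac1{100}+\frac8N}\,.
\]
Thus $\Delta^*\le\frac1{16}+\frac1{10}+o(1)$, which contradicts \eqref{eq:advantage} for large $N$.
\end{proof}

Theorems~\ref{th:upper} and~\ref{th:lower} give the separation.

\begin{corollary}
Let $F$ be either of the total functions $\COMM_{G_N}$ and $\CENT_{G_N}$, and let $n=\lceil\log\abs{G_N}\rceil$. Then
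\[
Q^1(F)=\Theta(\log n)\qquad\text{and}\qquad R^1(F)=\Omega(\sqrt n).
\]
\end{corollary}
\begin{proof}
By \eqref{eq:size}, only the quantum lower bound remains. Shi and Zhu \cite{ShiZhu} proved that a bounded-error protocol with $q$ qubits can be replaced by a classical one-way protocol with shared randomness and $2^{O(q)}$ bits. Theorem~\ref{th:lower} then forces $q=\Omega(\log n)$.
\end{proof}

\section{Arbitrary subgroups}

The exponential gap disappears if Alice may hold any subgroup of $G_N$, because the quantum cost then becomes large. This is not special to our groups. Let $e(G)$ be the largest prime power that is the order of an element of $G$.

\begin{proposition}\label{prop:all}
For all sufficiently large finite groups $G$,
\[
Q^1(\MEMB_G)=\Omega\left(\frac{\log\abs{G}}{(\log\log\abs{G})^2\,\log e(G)}\right).
\]
\end{proposition}
\begin{proof}
We use two known results. First, $Q^1(\MEMB_G)=\Omega(s)$ whenever $G$ has $s$ elements none of which lies in the subgroup generated by the others \cite{ALRT}. Second, $G$ has an abelian section $A$, that is, an abelian quotient of a subgroup, with $\log\abs{A}=\Omega(\log\abs{G}/(\log\log\abs{G})^2)$. This was observed by Pyber; for a proof see \cite[Proposition~5.1]{Sabatini}.

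Write $A$ as a direct product of $s$ nontrivial cyclic groups of prime-power order. Each of these orders divides the order of an element of $G$, so it is at most $e(G)$. Hence $s\ge\log\abs{A}/\log e(G)$. Choose a preimage in $G$ of a generator of each factor. None of the preimages lies in the subgroup generated by the others, so the first result applies.
\end{proof}

Since $R^1(\MEMB_G)=O(\log^2\abs{G})$ for every group, we obtain the following.

\begin{corollary}
For any family of groups of growing order with $\log e(G)=(\log\abs{G})^{o(1)}$,
\[
R^1(\MEMB_G)\le Q^1(\MEMB_G)^{2+o(1)} .
\]
\end{corollary}

\end{document}
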